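\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\chr}{char}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{exm}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Reducing Splittings and Interpolation at Isolated Zeros]
{Reducing Splittings and Interpolation at Isolated Zeros}
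\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies interpolation at the isolated zeros of a polynomial system.
We show that every function on $r$ isolated zeros of equations of degree at most $a$
is given by a polynomial of degree at most $a\ln r$, for any number of variables
and in any characteristic. For fixed $a\ge 2$, this order is optimal.
The proof constructs a Frobenius splitting that lowers degrees and maps a small power
of the ideal of the points into the ideal.
It also shows that a form of degree $d\ge1$ which does not vanish on a reduced
zero-dimensional complete intersection is nonzero at more than a fraction $e^{-d}$ of
its points. This is the bound of the Cayley--Bacharach conjecture of Eisenbud, Green and
Harris, up to a factor that depends only on $d$.
We further prove that a reduced curve of degree $r$, cut out in degree $a$, has
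regularity at most $3a\ln r+5a+2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field and $S=K[x_1,\ldots,x_n]$.
For an ideal $I\subseteq S$ of finite colength $r=\dim S/I\ge1$, the
{\it interpolation degree} $\delta(I)$ is the smallest $D$ such that the polynomials
of degree at most $D$ span $S/I$. For a finite set $\Gamma\subseteq K^n$ with vanishing
ideal $I$, we write $\delta(\Gamma)=\delta(I)$. The Castelnuovo--Mumford regularity
of $\Gamma\subseteq\P^n$ is $\delta(\Gamma)+1$.

It always holds that $\delta(\Gamma)\le r-1$, with equality for collinear points.
Many collinear points, however, cannot be isolated zeros of equations of low degree.
This paper answers the following question: {\it if $\Gamma$ consists of $r$ isolated
zeros of a system of bounded degree, how large can $\delta(\Gamma)$ be in terms of $r$?}
The cube $\{0,1\}^n$ is cut out by quadrics and has $\delta=\log_2 r$.

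\subsection{Cayley--Bacharach conjectures}

Let $X\subseteq\P^n$ be a reduced complete intersection of hypersurfaces of degrees
$a_1\le\cdots\le a_n$. The Cayley--Bacharach theorem (cf.~\cite{EGH96}) says that
\begin{equation}\label{CB}
\text{a form that is nonzero at exactly one point of $X$ has degree at least }
\textstyle\sum_i a_i-n .
\end{equation}
Eisenbud, Green and Harris \cite{EGH93,EGH96} conjectured a stronger statement, in which
grids are extremal among all complete intersections. For quadrics it has two equivalent forms.
\begin{itemize}
\item Every subset $\Gamma\subseteq X$ satisfies $\delta(\Gamma)\le\log_2|\Gamma|$.
\item A form of degree $d$ that does not vanish on $X$ is nonzero at no fewer than
$2^{-d}|X|$ points of $X$.
\end{itemize}
The second form concerns the minimum distance of evaluation codes on $X$, so positive
characteristic is of particular interest. For $d=1$ and $a_1\ge2$, the predicted
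number of points is $(a_1-1)a_2\cdots a_n$ (cf.~\cite{TVT13}).

\subsection{Existing work}

For grids, the conjectured bounds follow from the theorem of Alon and F\"uredi \cite{AF93}.
They are also known when the degrees $a_i$ grow quickly (Caviglia and Maclagan \cite{CM08})
and when the equations are products of linear forms (Abedelfatah \cite{Abe15}).
For an arbitrary $X$ and $d\le\sum_i a_i-n$, Gold, Little and Schenck \cite{GLS05} proved
that the form is nonzero at $\sum_i a_i-n-d+1$ points or more.
We refer to Caviglia and De Stefani \cite{CD21} for further bounds.

We also recall a 2026 announcement, by OpenAI, of a proof of the Eisenbud--Green--Harris
conjecture in characteristic zero. We have not checked it and do not use it.
It would give the exact bounds for subsets of complete intersections in characteristic
zero. It does not concern positive characteristic, or systems whose zero sets have
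components of positive dimension.

The classical regularity bounds are linear in the codimension or in the degree.
Bertram, Ein and Lazarsfeld \cite{BEL91} bound the regularity of a smooth complex variety of
codimension $c$, cut out in degree $a$, by $c(a-1)+1$. Gruson, Lazarsfeld and Peskine
\cite{GLP83} give the bound $r-n+2$ for a nondegenerate integral curve of degree $r$ in $\P^n$.

\subsection{Reducing splittings}

Suppose $\chr K=p>0$, and let $q$ be a power of $p$.

\begin{defi}
An additive map $\varphi:S\to S$ is a {\it reducing splitting} of level $q$ if,
for all $g,h\in S$,
\[
\varphi(1)=1,\qquad \varphi(g^qh)=g\,\varphi(h),\qquad \deg\varphi(h)\le(\deg h)/q .
\]
\end{defi}

Suppose $\varphi(I^m)\subseteq I$. To represent a class $g\in S/I$, we first find a
polynomial $h$ with $h\equiv g^q \pmod{I^m}$. Then $\varphi(h)\equiv g\pmod I$, and the
degree has been divided by $q$. The task is therefore to make $m/q$ small.
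The pigeonhole principle gives $m=nq$ for a set of points and any $\varphi$.
We show that a suitable $\varphi$ allows $m$ to be about $q\ln r$.

\begin{exm}\label{ex:cube}
Let $p$ be odd and let $I=\langle x_1^2-x_1,\ldots,x_n^2-x_n\rangle$. The polynomial
\[
F=\prod_{i=1}^n (x_i^2-x_i)^{(q-1)/2}
\]
has leading term $(x_1\cdots x_n)^{q-1}$, and it vanishes to order $n(q-1)/2$ at each
point of the cube. By Lemma~\ref{lm:split}, it determines a reducing splitting with
$\varphi(I^m)\subseteq I$ for $m=n(q-1)/2+1$. Every class modulo $I^m$ has a representative
of degree at most $n+2(m-1)=nq$. So $\delta(I)\le n$, which is the exact value.
\end{exm}

For a general set of points there is no formula for $F$. We obtain it by a volume argument.

\subsection{Contributions}

The following results hold in every characteristic.

\begin{itemize}
\item If $\Gamma$ consists of $r$ isolated zeros of any system of degree at most $a$, then
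\[
\delta(\Gamma)\le an\,(1-r^{-1/n})\le a\ln r .
\]
Nothing is assumed about the other zeros, and the bound extends to smoothable schemes
(Theorem~\ref{thm:isolated}). Thus the answer to the question above is $\Theta(\log r)$
for each fixed $a\ge2$.

\item If $\Gamma$ consists of $r$ simple zeros of $n$ equations of degrees $a_1,\ldots,a_n$, then
\[
\delta(\Gamma)\le a_1+\cdots+a_n-n\,(a_1\cdots a_n/r)^{1/n}
\]
(Theorem~\ref{thm:simple}). Equality holds for every full grid.

\item A form of degree $d$ that does not vanish on a reduced complete intersection $X$ is
nonzero at $(1+d/n)^{-n}|X|$ points of $X$ or more (Corollary~\ref{cor:SZ}).

\item A reduced curve of degree $r$, cut out in degree $a$, has regularity at most
$3a\ln r+5a+2$ (Theorem~\ref{thm:curve}).
\end{itemize}
We do not prove the conjecture of Eisenbud, Green and Harris itself. For quadrics we obtain
$2\ln r$ in place of $\log_2 r$, and $e^{-d}$ in place of $2^{-d}$.

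Several ingredients come from earlier work. Lemma~\ref{lm:box} is the volume argument
of de Fernex, Ein and Musta\c{t}\u{a} \cite{DEM04}, in the form for graded families
\cite{Mus02}; see \cite{TW04} for positive characteristic. Lemma~\ref{lm:split} is a
standard way to produce splittings (cf.~\cite{BK05,Knu09}). The comparison of ordinary and
Frobenius powers follows Hochster and Huneke \cite{HH90}. Limits of powers of ideals of
colliding points were studied by Rashkovskii and Thomas \cite{RT14}. The passage from jets to
interpolation is related to \cite{EV83,MS14}. The new step is to use the volume argument
to supply all but $\ln r$ of the multiplicity $n$ needed at each point, at no cost in degree.

\section{Preliminaries}

\noindent
{\bf Notation} \,
We write $\one=(1,\ldots,1)$ and $x^u=x_1^{u_1}\cdots x_n^{u_n}$.
Leading monomials refer to the graded lexicographic order. A monomial is {\it standard}
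for an ideal if it is not the leading monomial of any of its elements. The standard monomials
form a basis of the quotient. In characteristic $p$, the letter $q$ always denotes a power
of $p$, and $I^{[q]}$ is the ideal generated by the $q$-th powers of the elements of $I$.

\subsection{Frobenius powers and the trace}

In a regular ring of characteristic $p$, the Frobenius map is flat \cite{Kun69}.
Consequently, an ideal $J$ and its Frobenius power $J^{[q]}$ have the same associated primes.
If $J$ is generated by $c$ elements, then $J^{cq}\subseteq J^{[q]}$.

Let $\Tr:S\to S$ be the additive map such that
\[
\Tr\big(\lambda\, x^{qu+(q-1)\one}\big)=\lambda^{1/q}x^u\qquad(\lambda\in K,\ u\in\N^n),
\]
and which sends all other terms to zero. It satisfies $\Tr(g^qh)=g\Tr(h)$.
Hence $\Tr(I^{[q]})\subseteq I$ for every ideal $I$.

\begin{lemma}\label{lm:split}
If $F\in S$ has leading term $x^{(q-1)\one}$, then $\varphi(h)=\Tr(Fh)$ is a reducing
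splitting. Moreover, $\varphi(J)\subseteq I$ whenever $FJ\subseteq I^{[q]}$.
\end{lemma}
\begin{proof}
We have $\deg F=n(q-1)$. So the leading term is the only term of $F$ not killed by $\Tr$,
and $\varphi(1)=1$. The degree bound follows from
$\deg\Tr(H)\le(\deg H-n(q-1))/q$. The other claims follow from $\Tr(g^qh)=g\Tr(h)$.
\end{proof}

\subsection{Isolated zeros}

\begin{lemma}\label{lm:span}
Let $\fb=\langle f_1,\ldots,f_s\rangle$, and let $\Gamma$ be a set of isolated zeros of $\fb$.
There is a finite dimensional subspace $E\subseteq S$ with the following property.
If $\fa$ is an ideal whose zeros all lie in $\Gamma$, then $S/\fa$ is spanned by the products
$gf^\alpha$ with $g\in E$ and $f^\alpha=f_1^{\alpha_1}\cdots f_s^{\alpha_s}\notin\fa$.
\end{lemma}
\begin{proof}
Let $\fq$ be the intersection of the primary components of $\fb$ at the points of $\Gamma$.
It has finite colength, so we can choose $E$ with $S=E+\fq$. For every $N\ge 1$ we have
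$\fq=\fb+\fq^N$, as one checks locally. Thus $S=E+\sum_i f_iS+\fq^N$.
Substituting this identity into itself, and using $\fb\subseteq\fq$, gives
\[
S=\sum_{|\alpha|<N}Ef^\alpha+\fq^N .
\]
Choose $N$ with $\fq^N\subseteq\fa$, and discard the terms with $f^\alpha\in\fa$.
\end{proof}

\subsection{Smoothable ideals}

An ideal $I$ of finite colength is {\it smoothable} if it defines a fiber of a closed
subscheme of $B\times\A^n$ that is finite and flat over a smooth connected curve $B$ and has
reduced general fiber. Radical ideals, local complete intersections and monomial ideals of finite
colength are smoothable. We refer to \cite{CEVV09} for this notion. In particular, the scheme
formed by the isolated zeros of $n$ equations, with their multiplicities, is smoothable.

\subsection{Reduction to positive characteristic}\label{ssc:red}

It is enough to prove the results of \S\ref{sc:interp} and \S\ref{sc:curve} in positive
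characteristic. Indeed, if $\chr K=0$, the data are defined over a finitely generated
subring $\Lambda\subseteq K$. After we invert finitely many elements of $\Lambda$, the following hold.

\begin{itemize}
\item The quotient by $I$ is a free $\Lambda$-module of rank $r$. A smoothing of $I$ extends
over $\Lambda$, and it induces a smoothing in every geometric fiber.
\item Isolated zeros remain isolated. For $\fb\subseteq I$, this property is expressed by the
identities $u\equiv1\pmod I$ and $uI^N\subseteq\fb$ for some $u$ and $N$. Likewise, distinct
points remain distinct, nonzero Jacobians remain nonzero, and equations of integral
dependence persist.
\item A reduced projective curve extends to a flat family of geometrically reduced curves,
cut out by the same equations.
\end{itemize}
The residue fields of $\Lambda$ at maximal ideals are finite. If the polynomials of degree at most
$D$ span the quotient over one of them, then a maximal minor is nonzero, so they span it over $K$.
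If $h\notin I$, we may invert a nonzero coordinate of its class, and then $h\notin I$ in every fiber.
Regularity bounds pass to $K$ by semicontinuity of cohomology.

From now on, all proofs assume $\chr K=p>0$.

\section{Properties of reducing splittings}

A {\it graded family} is a decreasing sequence of ideals $S=\fa_0\supseteq\fa_1\supseteq\cdots$
of finite colength such that $\fa_l\fa_m\subseteq\fa_{l+m}$. For $\nu>0$, we say that it has
{\it volume at most $\nu$} if
\[
\dim S/\fa_m\le(\nu+o(1))\,m^n/n!\qquad(m\to\infty).
\]

\subsection{Leading monomials of a graded family}

\begin{lemma}\label{lm:box}
Let $(\fa_m)$ be a graded family of volume at most $\nu$, and let $0<\mu<n\nu^{-1/n}$.
For all large $q$, the ideal $\fa_{\lceil\mu q\rceil}$ contains a polynomial with
leading term $x^{(q-1)\one}$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the set of all $u/m$ such that $m\ge1$ and $x^u$ is the leading monomial of an
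element of $\fa_m$. Taking products of powers shows that $\Sigma$ is closed under rational
convex combinations. Multiplying powers by monomials shows that it is closed under adding
nonnegative rational vectors. So its closure $P\subseteq\R^n$ is convex, and $P+\R^n_{\ge0}=P$.

We claim that $\one/\mu$ is an interior point of $P$. Otherwise, there is $\omega\ne0$ such that
$\omega\cdot y\ge\omega\cdot\one/\mu$ for all $y\in P$. Necessarily $\omega\ge0$, and we scale
it so that $\sum_i\omega_i=1$. Every $x^u$ with $\omega\cdot u<m/\mu$ is then standard for
$\fa_m$. Since $\fa_m$ has finite colength, all $\omega_i$ are positive. The unit cubes based at
these exponents cover the simplex $\{y\ge0:\omega\cdot y<m/\mu\}$. By the inequality of
arithmetic and geometric means,
\[
\dim S/\fa_m\ \ge\ \frac{(m/\mu)^n}{n!\,\omega_1\cdots\omega_n}\ \ge\
\Big(\frac n\mu\Big)^n\frac{m^n}{n!}.
\]
This gives $\nu\ge(n/\mu)^n$, a contradiction.

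By the claim, some $f\in\fa_m$ has a leading monomial $x^u$ with $u_i<m/\mu$ for all $i$.
Let $\ell=\lceil\mu q/m\rceil$. Then $f^\ell\in\fa_{\lceil\mu q\rceil}$, and
$\ell u_i\le q-1$ for all $i$ when $q$ is large. A multiple of $f^\ell$ by a single term has the
required leading term.
\end{proof}

\subsection{Existence of splittings}

\begin{theorem}\label{thm:split}
Let $I$ be an ideal of finite colength, and let $(\fa_m)$ be a graded family of volume at most
$\nu$. Suppose $w$ is a positive integer such that $\fa_{wq}\subseteq I^{[q]}$ for all $q$, and
suppose
\[
\kappa_0:=w-n\nu^{-1/n}\ \ge\ 0 .
\]
Then we have the following properties.
\begin{itemize}
\item[(i)] For every $\kappa>\kappa_0$ and all large $q$, there is a reducing splitting $\varphi$
of level $q$ with $\varphi(\fa_{\lceil\kappa q\rceil})\subseteq I$.
\item[(ii)] If there are constants $b,C>0$ such that every $S/\fa_m$ is spanned by polynomials of
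degree at most $bm+C$, then $\delta(I)\le b\kappa_0$.
\end{itemize}
\end{theorem}
\begin{proof}
(i) If $\kappa\ge w$, let $F=x^{(q-1)\one}$. Otherwise, apply Lemma~\ref{lm:box} with
$\mu=w-\kappa$ to get $F\in\fa_{\lceil\mu q\rceil}$. In both cases,
\[
F\,\fa_{\lceil\kappa q\rceil}\subseteq\fa_{wq}\subseteq I^{[q]},
\]
and Lemma~\ref{lm:split} applies.

(ii) Let $\varphi$ be as in (i), and let $m=\lceil\kappa q\rceil$. For $g\in S$, choose $h$ of degree
at most $bm+C$ with $g^q-h\in\fa_m$. Then
\[
g-\varphi(h)=\varphi(g^q-h)\in I,\qquad \deg\varphi(h)\le b\kappa+(b+C)/q .
\]
So $\delta(I)\le b\kappa+(b+C)/q$. Now let $q\to\infty$, and then $\kappa\to\kappa_0$.
\end{proof}

\subsection{The graded family of a smoothable ideal}

For a set of points, the ordinary powers of its ideal have volume $r$. For a nonreduced
scheme their volume can be much larger, so we take limits instead.

\begin{prop}\label{pro:smooth}
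Let $I$ be a smoothable ideal of colength $r$. There is a graded family $(\fa_m)$ such that
\[
\fa_1=I,\qquad \dim S/\fa_m=r\binom{m+n-1}{n},\qquad \fa_{nq}\subseteq I^{[q]}\ \text{ for all } q .
\]
\end{prop}
\begin{proof}
Complete the base of a smoothing at the special point, and make a finite base change.
We obtain, over $R=K[[t]]$, an ideal $J\subseteq R[x]$ such that $R[x]/J$ is free of rank $r$
and $J$ reduces to $I$ modulo $t$. Over the fraction field $L$ of $R$, it defines $r$ distinct
$L$-points, with maximal ideals $\fm_1,\ldots,\fm_r\subseteq L[x]$. Let
\[
J_m=R[x]\cap\fm_1^m\cap\cdots\cap\fm_r^m ,
\]
and let $\fa_m$ be the image of $J_m$ in $S$. Then $J_1=J$ and $J_lJ_m\subseteq J_{l+m}$.

The module $R[x]/J_m$ is torsion free. It is finite over $R$, because $J^m\subseteq J_m$.
So it is free of rank $r\binom{m+n-1}{n}$, and this is the colength of $\fa_m$.

Each $\fm_i$ has $n$ generators, so
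\[
J_{nq}\subseteq\fm_1^{[q]}\cap\cdots\cap\fm_r^{[q]}=J^{[q]}L[x].
\]
The ring $R[x]$ is regular, and $t$ is a nonzerodivisor modulo $J$. Hence $t$ is a nonzerodivisor
modulo $J^{[q]}$, and $J_{nq}\subseteq J^{[q]}$. Reducing modulo $t$ gives the last claim.
\end{proof}

\section{Interpolation at isolated zeros}\label{sc:interp}

\subsection{Arbitrary systems}

\begin{theorem}\label{thm:isolated}
Let $I$ be a smoothable ideal of colength $r$, for instance the ideal of $r$ distinct points.
Suppose $f_1,\ldots,f_s\in I$ have degrees at most $a$, and every zero of $I$ is an isolated
zero of $f_1,\ldots,f_s$. Then
\[
\delta(I)\le an\,(1-r^{-1/n})\le a\ln r .
\]
\end{theorem}
\begin{proof}
The family in Proposition~\ref{pro:smooth} satisfies the hypotheses of Theorem~\ref{thm:split}
with $\nu=r$ and $w=n$. So $\kappa_0=n(1-r^{-1/n})$. Since $I^m\subseteq\fa_m$, we have
$f^\alpha\in\fa_m$ whenever $|\alpha|\ge m$. By Lemma~\ref{lm:span}, the quotient $S/\fa_m$ is
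spanned by polynomials of degree at most $am+C$, with $C$ independent of $m$.
The first inequality follows from Theorem~\ref{thm:split}(ii). The second follows from
$1-e^{-y}\le y$, with $y=(\ln r)/n$.
\end{proof}

Equivalently, if $r$ isolated zeros of a system of degree at most $a$ fail to impose independent
conditions on polynomials of degree $m$, then $r\ge e^{(m+1)/a}$.

\subsection{Square systems}

For simple zeros, we can give each equation its own weight.

\begin{theorem}\label{thm:simple}
Let $f_1,\ldots,f_n\in S$ have degrees $a_1,\ldots,a_n\ge1$. Let $\Gamma$ be a set of $r\ge1$
common zeros at which their Jacobian determinant is nonzero. Then
\[
\delta(\Gamma)\le a_1+\cdots+a_n-n\Big(\frac{a_1\cdots a_n}{r}\Big)^{1/n}.
\]
\end{theorem}
\begin{proof}
The completed local ring at each point of $\Gamma$ is $K[[f_1,\ldots,f_n]]$.
Give $f^\alpha$ the weight $\sum_i a_i\alpha_i$. Let $\fa_m$ be the ideal of polynomials whose
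expansion at every point of $\Gamma$ involves only monomials $f^\alpha$ of weight at least $m$.
This is a graded family. The colength of $\fa_m$ is $r$ times the number of monomials of weight
less than $m$, so the family has volume at most $\nu=r/(a_1\cdots a_n)$.

Let $w=\sum_i a_i$, and let $I$ be the ideal of $\Gamma$. A monomial $f^\alpha$ of weight at least
$wq$ has some $\alpha_i\ge q$. Hence $\fa_{wq}\subseteq I^{[q]}$. Moreover,
$w\ge n(a_1\cdots a_n)^{1/n}\ge n\nu^{-1/n}$.

If $f^\alpha\notin\fa_m$, then its weight, which is its degree, is less than $m$.
By Lemma~\ref{lm:span}, the quotient $S/\fa_m$ is spanned by polynomials of degree at most $m+C$.
The conclusion follows from Theorem~\ref{thm:split}(ii) with $b=1$.
\end{proof}

\subsection{The Cayley--Bacharach bound}

\begin{cor}\label{cor:SZ}
Let $X\subseteq\P^n$ be a reduced zero-dimensional complete intersection, and let $G$ be a form
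of degree $d\ge1$ that does not vanish on $X$. Then
\[
\big|\{y\in X: G(y)\ne0\}\big|\ \ge\ \Big(1+\frac dn\Big)^{-n}|X|\ >\ e^{-d}\,|X| .
\]
\end{cor}
\begin{proof}
Let $a_1,\ldots,a_n$ be the degrees of the equations, so $|X|=a_1\cdots a_n$. Choose an affine
chart containing $X$. Let $\Gamma=\{y\in X:G(y)\ne0\}$ and $r=|\Gamma|$. There is a form $H$ of
degree $\delta(\Gamma)$ that is nonzero at exactly one point of $\Gamma$. Then $GH$ is nonzero at
exactly one point of $X$. By \eqref{CB} and Theorem~\ref{thm:simple},
\[
\sum_i a_i-n-d\ \le\ \delta(\Gamma)\ \le\ \sum_i a_i-n\,(|X|/r)^{1/n}.
\]
This gives $(|X|/r)^{1/n}\le1+d/n$.
\end{proof}

In particular, a hyperplane that does not contain $X$ misses more than $|X|/e$ of its points,
whatever the number and the degrees of the equations.

\subsection{Integral closures}

The Brian\c{c}on--Skoda theorem (cf.~\cite{HH90}) says that $I$ contains the integral closure of
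$I^n$. For smoothable ideals, the same splittings remove the dependence on $n$.

\begin{cor}\label{cor:BS}
Let $I$ be a smoothable ideal of colength $r$. If $k>n(1-r^{-1/n})$ is an integer, for instance if
$k>\ln r$, then $I$ contains the integral closure of $I^k$.
\end{cor}
\begin{proof}
Let $h$ be integral over $I^k$. There is $N$ such that $h^j\in I^{k(j-N)}$ for all $j\ge N$.
Choose $\kappa$ with $n(1-r^{-1/n})<\kappa<k$, and let $(\fa_m)$ be as in
Proposition~\ref{pro:smooth}. For large $q$, we have
$h^q\in I^{\lceil\kappa q\rceil}\subseteq\fa_{\lceil\kappa q\rceil}$.
By Theorem~\ref{thm:split}(i), $h=\varphi(h^q)\in I$.
\end{proof}

\section{Regularity of curves}\label{sc:curve}

In this section, $S=K[x_0,\ldots,x_n]$ with $n\ge3$. Let $C\subseteq\P^n$ be a reduced curve of
degree $r$. It may be singular or reducible, and all its components have dimension one.
Denote by $I$ its homogeneous ideal and by $\cI$ its ideal sheaf. The symbolic power $I^{(m)}$
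consists of the polynomials that vanish to order at least $m$ at the general points of the
cone over $C$. We set
\[
c=n-1,\qquad \kappa=2\ln r+4,\qquad k=\lfloor\kappa\rfloor+1 .
\]

\subsection{A splitting for the curve}

We use the following theorem of Gr\"unbaum \cite{Gru60}: a half-space whose boundary passes through
the centroid of a convex body contains at least a fraction $1/e$ of its volume.

\begin{prop}\label{pro:curve}
For all large $q$, there is a form $F$ with leading term $(x_0\cdots x_n)^{q-1}$ such that
$FI^{kq}\subseteq I^{[q]}$.
\end{prop}
\begin{proof}
The associated primes of $I^{[q]}$ are the minimal primes of $I$, and the local rings at these primes are
regular of dimension $c$. Hence $I^{(cq)}\subseteq I^{[q]}$. If $c\le\kappa$, we can take
$F=(x_0\cdots x_n)^{q-1}$. So assume $\mu:=c-\kappa>0$.

Let $\Delta=\{y\in\R^{n+1}_{\ge0}:\sum_i y_i=n+1\}$. Let $\Sigma\subseteq\Delta$ be the set of all $u/s$,
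where $s\ge1$ and $x^u$ is the leading monomial of a form of degree $(n+1)s$ in $I^{(\lceil\mu s\rceil)}$.
As before, $\Sigma$ is closed under rational convex combinations. We claim that $\one\in\Sigma$.

First, we bound the number of standard monomials from above. Choose linear coordinates
$z_0,\ldots,z_n$ such that the subspaces on which $z_0,z_1$ are constant are transversal to the
cone over $C$ at a general point of each component. Suppose all Hasse derivatives of a form $G$ in
$z_2,\ldots,z_n$, of orders less than $m$, lie in $I$. Then $G$ vanishes to order at least $m$
on these transversal slices, so $G\in I^{(m)}$. Also, $\dim(S/I)_j\le r(j+1)$, because a form of degree $j$
that vanishes at $r_ij+1$ points of a component of degree $r_i$ vanishes on that component. Therefore
\[
\dim\big(S/I^{(m)}\big)_t\ \le\ r\sum_{j<m}\binom{j+c-1}{c-1}(t-j+1)\qquad(m\le t).
\]
The sum counts the monomials of degree $t$ whose degree in $z_2,\ldots,z_n$ is less than $m$.
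Take $t=(n+1)s$ and $m=\lceil\mu s\rceil$, and let $s\to\infty$. The proportion of these monomials
tends to the relative volume of $\{y\in\Delta:y_0+y_1>2+\kappa\}$, which is
\[
(1-\theta)^{n-1}\big(1+(n-1)\theta\big),\qquad \theta=\frac{2+\kappa}{n+1}<1 .
\]
Since $(n-1)\theta=2+\kappa-2\theta$ lies between $\kappa$ and $2+\kappa$, this is at most
$(3+\kappa)e^{-\kappa}$. So the proportion of standard monomials for $I^{(m)}$ in degree $t$ is
asymptotically at most
\[
r(3+\kappa)e^{-\kappa}=\frac{7+2\ln r}{e^4r}\le\frac7{e^4}<\frac1e .
\]

Next, suppose the centroid $\one$ of $\Delta$ is not in the relative interior of the convex hull of
$\Sigma$. Then $\Sigma$ misses an open half of $\Delta$ bounded by a hyperplane through $\one$.
By Gr\"unbaum's theorem, the proportion of standard monomials is asymptotically at least $1/e$.
This is a contradiction. So $\one$ is a convex combination of points of $\Sigma$. All these points are
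rational, so the coefficients can be chosen rational, and the claim follows.

Thus there are $s$ and a form $f\in I^{(\lceil\mu s\rceil)}$ with leading term $(x_0\cdots x_n)^s$. Let
\[
\ell=\lfloor(q-1)/s\rfloor,\qquad F=f^\ell\,(x_0\cdots x_n)^{q-1-\ell s}.
\]
Then $F$ vanishes to order at least $\mu(q-s)$ along $C$. Since $k>\kappa$, we have
$\mu(q-s)+kq\ge cq$ for large $q$. Hence $FI^{kq}\subseteq I^{(cq)}\subseteq I^{[q]}$.
\end{proof}

\subsection{The regularity bound}

We need one more known result \cite{CHT99,Kod00}. If a homogeneous ideal $\fb$ is generated in degrees at most $a$,
then $\reg(\fb^m)\le am+C_0$ for a constant $C_0$ and all $m\ge1$.

\begin{theorem}\label{thm:curve}
Let $C\subseteq\P^n$ be a reduced curve of degree $r$ that is cut out, as a scheme, by forms of degree at
most $a$. Then
\[
\reg C\le3a\ln r+5a+2 .
\]
\end{theorem}
\begin{proof}
A general hyperplane $H$ meets $C$ in a set $\Gamma$ of $r$ distinct points, which is cut out in degree $a$.
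By Theorem~\ref{thm:isolated}, $\rho:=\delta(\Gamma)\le a\ln r$. The exact sequence
\[
0\to\cI(t-1)\to\cI(t)\to\cI_{\Gamma/H}(t)\to0
\]
shows that $H^2(\cI(t-1))\to H^2(\cI(t))$ is injective for $t\ge\rho$. By Serre vanishing,
\begin{equation}\label{H2}
H^1(\cO_C(t))=H^2(\cI(t))=0\qquad(t\ge\rho-1).
\end{equation}

Now fix $t\ge ak+\rho+1$. Let $F$ be as in Proposition~\ref{pro:curve}, and let $\varphi(h)=\Tr(Fh)$, where
the trace is taken in $n+1$ variables. By Lemma~\ref{lm:split}, $\varphi(g^q)=g$ and
$\varphi(I^{kq})\subseteq I$. The map $\varphi$ sends forms of degree $qj$ to forms of degree $j$. It extends to
localizations by $\varphi(h/g^q)=\varphi(h)/g$. So the inclusion $\cI^k(t)\subseteq\cI(t)$ factors, as a map of
sheaves of abelian groups, as
\[
\cI^k(t)\xrightarrow{\ g\mapsto g^q\ }\cI^{kq}(qt)\xrightarrow{\ \varphi\ }\cI(t).
\]
Apply the result of \cite{CHT99,Kod00} to the ideal generated by the equations of $C$. Since $t>ak$, it gives
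$H^1(\cI^{kq}(qt))=0$ for large $q$. Hence the map $H^1(\cI^k(t))\to H^1(\cI(t))$ is zero, and
$H^1(\cI(t))$ embeds in $H^1\big((\cI/\cI^k)(t)\big)$.

The sheaf $\cI/\cI^k$ is filtered by the sheaves $\cI^j/\cI^{j+1}$ with $1\le j<k$. Each of them is a quotient of
a direct sum of copies of $\cO_C(-aj)$. The functor $H^1$ is right exact on sheaves supported on $C$.
So \eqref{H2} gives $H^1\big((\cI/\cI^k)(t)\big)=0$, and therefore $H^1(\cI(t))=0$.

Finally, $H^i(\cI(t))=H^i(\cO_{\P^n}(t))=0$ for $i\ge3$ and $t\ge-n$. We conclude that
\[
\reg C\le ak+\rho+2\le a(2\ln r+5)+a\ln r+2 .\qedhere
\]
\end{proof}

\section{Examples}

The examples below compare the bounds with exact values.

\begin{exm}
Let $\Gamma=A_1\times\cdots\times A_n$ with $|A_i|=a_i$. Then $r=a_1\cdots a_n$ and
$\delta(\Gamma)=\sum_i a_i-n$. So Theorem~\ref{thm:simple} is an equality for every sequence of degrees.
When all $a_i$ equal $a$, the first bound in Theorem~\ref{thm:isolated} is an equality as well, and
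$\delta(\Gamma)=(a-1)\log_a r$. For fixed $a\ge2$, the order $\log r$ cannot be improved.
\end{exm}

\begin{exm}
Let $X$ be a reduced complete intersection of $100$ quadrics in $\P^{100}$, and let $G$ be a form of degree $10$
that does not vanish on $X$. The bound of \cite{GLS05} gives $91$ points at which $G$ is nonzero.
Corollary~\ref{cor:SZ} gives $(2/1.1)^{100}>2^{86}$ points. The conjectured number is $2^{90}$.
It is attained by $x_1\cdots x_{10}$ on the cube.
\end{exm}

\begin{exm}
The ideal $I=\langle x_1^a,\ldots,x_n^a\rangle$ has colength $r=a^n$. The monomial $(x_1\cdots x_n)^{a-1}$ is not in
$I$, and it is integral over $I^k$ exactly when $k\le n(1-1/a)=n(1-r^{-1/n})$. So the threshold in
Corollary~\ref{cor:BS} is exact for all $n$ and $a$.
\end{exm}

\begin{exm}
A smooth complete intersection of $n-1$ quadrics in $\P^n$ has degree $r=2^{n-1}$ and regularity $\log_2r+1$.
So Theorem~\ref{thm:curve} has the optimal order in $r$.
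\end{exm}

\begin{remark}
The method has three limitations. First, the bound $a\ln r$ exceeds the value $(a-1)\log_a r$ for grids by the factor
$a\ln a/(a-1)$, which is about $1.39$ for quadrics. Second, Proposition~\ref{pro:smooth} needs a smoothing, so
Theorem~\ref{thm:isolated} and Corollary~\ref{cor:BS} say nothing about nonsmoothable ideals. Third, the proof of
Theorem~\ref{thm:curve} uses the right exactness of $H^1$, and we do not have an analogue in higher dimensions.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Abe15}
A.~Abedelfatah. On the Eisenbud--Green--Harris conjecture.
{\it Proc. Amer. Math. Soc.} 143 (2015), 105--115.

\bibitem{AF93}
N.~Alon and Z.~F\"uredi. Covering the cube by affine hyperplanes.
{\it European J. Combin.} 14 (1993), 79--83.

\bibitem{BEL91}
A.~Bertram, L.~Ein and R.~Lazarsfeld. Vanishing theorems, a theorem of Severi, and the equations defining
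projective varieties. {\it J. Amer. Math. Soc.} 4 (1991), 587--602.

\bibitem{BK05}
M.~Brion and S.~Kumar. {\it Frobenius splitting methods in geometry and representation theory}.
Birkh\"auser, 2005.

\bibitem{CEVV09}
D.~Cartwright, D.~Erman, M.~Velasco and B.~Viray. Hilbert schemes of 8 points.
{\it Algebra Number Theory} 3 (2009), 763--795.

\bibitem{CD21}
G.~Caviglia and A.~De Stefani. A Cayley--Bacharach theorem for points in $\P^n$.
{\it Bull. Lond. Math. Soc.} 53 (2021), 1185--1195.

\bibitem{CM08}
G.~Caviglia and D.~Maclagan. Some cases of the Eisenbud--Green--Harris conjecture.
{\it Math. Res. Lett.} 15 (2008), 427--433.

\bibitem{CHT99}
S.~D.~Cutkosky, J.~Herzog and N.~V.~Trung. Asymptotic behaviour of the Castelnuovo--Mumford regularity.
{\it Compositio Math.} 118 (1999), 243--261.

\bibitem{DEM04}
T.~de Fernex, L.~Ein and M.~Musta\c{t}\u{a}. Multiplicities and log canonical threshold.
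{\it J. Algebraic Geom.} 13 (2004), 603--615.

\bibitem{EGH93}
D.~Eisenbud, M.~Green and J.~Harris. Higher Castelnuovo theory.
{\it Ast\'erisque} 218 (1993), 187--202.

\bibitem{EGH96}
D.~Eisenbud, M.~Green and J.~Harris. Cayley--Bacharach theorems and conjectures.
{\it Bull. Amer. Math. Soc.} 33 (1996), 295--324.

\bibitem{EV83}
H.~Esnault and E.~Viehweg. Sur une minoration du degr\'e d'hypersurfaces s'annulant en certains points.
{\it Math. Ann.} 263 (1983), 75--86.

\bibitem{GLS05}
L.~Gold, J.~Little and H.~Schenck. Cayley--Bacharach and evaluation codes on complete intersections.
{\it J. Pure Appl. Algebra} 196 (2005), 91--99.

\bibitem{Gru60}
B.~Gr\"unbaum. Partitions of mass-distributions and of convex bodies by hyperplanes.
{\it Pacific J. Math.} 10 (1960), 1257--1261.

\bibitem{GLP83}
L.~Gruson, R.~Lazarsfeld and C.~Peskine. On a theorem of Castelnuovo, and the equations defining space curves.
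{\it Invent. Math.} 72 (1983), 491--506.

\bibitem{HH90}
M.~Hochster and C.~Huneke. Tight closure, invariant theory, and the Brian\c{c}on--Skoda theorem.
{\it J. Amer. Math. Soc.} 3 (1990), 31--116.

\bibitem{Knu09}
A.~Knutson. Frobenius splitting, point-counting, and degeneration. arXiv:0911.4941.

\bibitem{Kod00}
V.~Kodiyalam. Asymptotic behaviour of Castelnuovo--Mumford regularity.
{\it Proc. Amer. Math. Soc.} 128 (2000), 407--411.

\bibitem{Kun69}
E.~Kunz. Characterizations of regular local rings of characteristic $p$.
{\it Amer. J. Math.} 91 (1969), 772--784.

\bibitem{Mus02}
M.~Musta\c{t}\u{a}. On multiplicities of graded sequences of ideals.
{\it J. Algebra} 256 (2002), 229--249.

\bibitem{MS14}
M.~Musta\c{t}\u{a} and K.~Schwede. A Frobenius variant of Seshadri constants.
{\it Math. Ann.} 358 (2014), 861--878.

\bibitem{RT14}
A.~Rashkovskii and P.~J.~Thomas. Powers of ideals and convergence of Green functions with colliding poles.
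{\it Int. Math. Res. Not.} (2014), 1253--1272.

\bibitem{TW04}
S.~Takagi and K.-i.~Watanabe. On F-pure thresholds.
{\it J. Algebra} 282 (2004), 278--297.

\bibitem{TVT13}
\c{S}.~Toh\v{a}neanu and A.~Van Tuyl. Bounding invariants of fat points using a coding theory construction.
{\it J. Pure Appl. Algebra} 217 (2013), 269--279.

\end{thebibliography}

\end{document}
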